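\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\LM}{\mathrm{LM}}
\newcommand{\Pin}{\mathrm{Pin}}
\newcommand{\const}{\mathrm{const}\cdot}

\begin{document}

\title{Monopoles and barbell diffeomorphisms of the $4$--sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the smooth mapping class group of $S^4$ is not generated by
barbell diffeomorphisms and twists along Montesinos twins, even if the
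$2$--spheres involved are allowed to be arbitrarily knotted. The proof uses a
$\Pin(2)$--equivariant gluing theorem for families of monopole maps, in which
an explicit ungluing map converts surgery on a circle into a condition on
holonomy.
\end{abstract}

\tableofcontents

\section{Introduction}

We prove here that barbell diffeomorphisms and twists along Montesinos twins do
not generate $\pi_0\Diff^+(S^4)$. The tool is a gluing theorem for
one-parameter families of $4$--manifolds containing long necks with
cross-section $S^1\times S^2$.

Both kinds of diffeomorphisms come from a single construction. Surgery on a link
of $2$--spheres in $S^4$ produces a $4$--manifold $M$ containing a framed link
$\gamma$ of circles. An isotopy of $M$ which brings $\gamma$ back to its initial
position ends in a diffeomorphism of the exterior of $\gamma$, and this exterior
is also a piece of $S^4$. We call the resulting diffeomorphism of $S^4$ a
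\emph{surgery diffeomorphism}.

Barbells were introduced by Budney--Gabai~\cite{BG}, who used them to show that
$\pi_0\Diff(S^1\times S^3)$ is infinitely generated. Twin twists arose in Gay's
study of Cerf theory on $S^4$~\cite{Gay}. Gay--Hartman~\cite{GH} proved that the
twists along half-unknotted twins generate a group of order at most two, and
Gabai--Gay--Hartman~\cite{GGH} have announced that this group is non-trivial.
Kosanovi\'c~\cite{Kos} related barbells, twin twists and the theta classes of
Watanabe~\cite{Wat} to the construction above. One is led to ask whether every
mapping class of $S^4$ is a product of classes of this kind.

The strongest result known to us is due to Kang--Park--Taniguchi~\cite{KPT}.
They showed that an invariant of Lin--Mukherjee~\cite{LinMuk} defines a
surjective homomorphism $\LM:\pi_0\Diff^+(S^4)\to\Z/2$. They also showed that
$\LM$ vanishes on twists along \emph{half-unknotted} twins, which answered a
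question of Gay. Their vanishing argument constructs a fibrewise metric of
positive scalar curvature by surgery. It does not extend to knotted spheres,
because $M$ may then have no such metric; it can for instance be aspherical.

We will prove that $\LM$ vanishes on every surgery diffeomorphism, for every
link and every isotopy (Theorem~\ref{thm:vanishing}). The question above
therefore has a negative answer (Theorem~\ref{thm:generation}). As a second
application, we extend the exotic diffeomorphisms of \cite{KPT} from
$\Z/2$--homology spheres to all closed oriented $4$--manifolds with
$H_2(\,\cdot\,;\Z/2)=0$, and show that there, too, they are not products of
barbell diffeomorphisms and twin twists (Theorem~\ref{thm:b1}). The
non-vanishing of $\LM$ is taken from \cite{KPT}. We do not decide whether any
particular barbell diffeomorphism of $S^4$ is non-trivial.

Our method comes from Fr\o yshov's treatment of gluing~\cite{Fr}, in three
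respects. The comparison is made by an explicit \emph{ungluing map}, which goes
from the glued manifold to the pieces. The circle parameter that accompanies a
reducible on the neck is read off by a holonomy, which is adjoined to the
monopole map as an extra component. Finally, linear operators are spliced by
slowly varying cut-off functions, in spaces whose weights grow along the neck.

In \cite{Fr} the reducible is isolated, the holonomy is taken along the neck, and
the moduli spaces are regular. In our case the reducibles form a circle, the
holonomy is taken around the factor $S^1$, and we must preserve the $\Pin(2)$
symmetry. We therefore unglue whole configuration spaces rather than moduli
spaces. To make the ungluing map invertible we add a copy of the cylinder. This
device is borrowed from Bauer's proof of the connected sum formula~\cite{Bauer}
and from the total gluing map of Hofer--Wysocki--Zehnder~\cite{HWZ}.

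The principle that surgery on a circle cuts down the moduli space by a holonomy
is not new. For numerical invariants, including those of families, see
Qiu~\cite{Qiu}. For the real Bauer--Furuta invariant of a single manifold, see
Miyazawa--Park--Taniguchi~\cite{MPT}. A general stable homotopy gluing theorem
for single manifolds is due to Khandhawit--Lin--Sasahira~\cite{KLS}. What we
need is a version which is both $\Pin(2)$--equivariant and parametrized, and we
give a direct proof of it.

\section{The gluing theorem}

\subsection{Statement of theorem}

Set $G=\Pin(2)$. We consider Hilbert bundles over the circle which are sums of a
\emph{real part}, where $\mathrm U(1)\subset G$ acts trivially and $j$ acts by
$-1$, and a \emph{quaternionic part}, where $G$ acts by scalar multiplication.

\begin{defn}
Let $\Theta=\cD+\cQ:\cE\to\cF$ be a continuous, fibre-preserving, equivariant map
between two such bundles, and let $B\subset\cE$ be the bundle of closed balls of
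some radius. The pair $(\Theta,B)$ is \emph{admissible} if
\begin{itemize}
\item $\cD$ is a continuous family of linear Fredholm operators, which are
invertible on the real part and have index $0$ on the quaternionic part,
\item $\cQ$ vanishes on the real part and maps bounded sets to precompact sets,
\item $\Theta$ has no zero on $\partial B$.
\end{itemize}
\end{defn}

Finite-dimensional approximation \cite{BF,Szymik} turns an admissible pair into a
family of stable $G$--maps between spheres. The real parts of source and target
are identified by $\cD$. The quaternionic index bundle has a trivialization over
the circle, unique up to homotopy because $\mathrm{Sp}(n)$ is connected and
simply connected. As in \cite[Section~2]{KPT} one obtains an element of
\[[S^1_+,S^0]^G=\pi_0^G(S^0)\oplus\pi_1^G(S^0),\]
whose second component we denote by $\beta(\Theta,B)$. We will use the following
standard properties of this construction.
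\begin{description}
\item[(P1)] The class $\beta(\Theta,B)$ is constant along a homotopy of
admissible pairs.
\item[(P2)] If $B$ contains all zeros of $\Theta$, then the class is independent
of $B$ and is written $\beta(\Theta)$. It is unchanged by equivariant
isomorphisms of $\cE$ and $\cF$.
\item[(P3)] If $\cD'$ is a family of linear isomorphisms, then
$\beta(\Theta\oplus\cD')=\beta(\Theta)$ and $\beta(\cD')=0$.
\end{description}

Now let $Z$ be a closed connected spin $4$--manifold with $b_2(Z)=0$, and set
$k=b_1(Z)$. Fix a basis of $H^3(Z;\R)$. By \emph{data} on $Z$ we mean a metric
$g$, a smooth function $\rho\ge0$ which is not identically zero, and closed
$3$--forms $\nu_1,\dots,\nu_k$ representing this basis. For $c\in i\R$, an
imaginary $1$--form $a$ and a positive spinor $\Phi$, set
\begin{equation}\label{eqn:Theta}
\Theta(c,a,\Phi)=\big(d^*a+c\rho,\ d^+a-q(\Phi),\ D\Phi+a\cdot\Phi,\ h(a)\big),
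\end{equation}
where
\[h(a)=\Big(\int_Za\wedge\nu_1,\dots,\int_Za\wedge\nu_k\Big)\in(i\R)^k.\]
Here $D$ is the spin Dirac operator and $q$ is the quadratic map of the
Seiberg--Witten equations. We write $\cD$ and $\cQ$ for the linear and quadratic
parts of $\Theta$. Fix an integer $m\ge5$ and regard $\Theta$ as a map from
$L^2_m$ to $L^2_{m-1}$. It is $G$--equivariant.

Let $f$ be an orientation preserving diffeomorphism of $Z$ acting trivially on
$H^3(Z;\R)$, and let $\tilde f$ be a lift of $f$ to the spin structure. Choose a
path of data, parametrized by $u\in[0,1]$ and constant near the end-points,
which ends at the image under $f$ of its starting point. Identifying the two ends
by $\tilde f$ gives a family of maps \eqref{eqn:Theta} over the circle.

\begin{lemma}\label{lemma:closed}
This family has bounded zero set and is admissible on large balls. Its class
$\beta(Z,\tilde f):=\beta(\Theta)$ depends only on the isotopy class of the spin
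diffeomorphism $\tilde f$.
\end{lemma}

\begin{proof}
Suppose $(c,a)$ lies in the kernel of the real part of $\cD$. Integrating the
first component gives $c=0$. Then $a$ is harmonic, and $h(a)=0$ implies $a=0$.
The index of the real part is $(b_1-1-b^+)+1-k=0$, so it is invertible. The Dirac
operator has index $0$ because the signature vanishes.

At a zero of $\Theta$ we have $c=0$, and the Weitzenb\"ock formula gives the
usual bound on $\sup|\Phi|$. Invertibility of the real part then bounds $a$ in
$L^2_1$, and elliptic bootstrapping bounds $(a,\Phi)$ in $L^2_m$. These bounds
are uniform over compact sets of data.

The allowed paths of data form a convex set, so by (P1) the class is independent
of the path. A change of basis in $H^3$ is an isomorphism of the target. Thus
the class depends only on the mapping torus of $\tilde f$, as a bundle with
fibrewise spin structure, and an isotopy induces an isomorphism of such bundles.
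\end{proof}

Suppose $Z=X$ is a $\Z/2$--homology sphere, with its unique spin structure. Then
$h$ is absent, and the variable $c$ only adds a one-dimensional linear
isomorphism to the usual monopole map. Hence $\beta(X,\tilde f)$ is the reduced
family Bauer--Furuta invariant used in \cite{KPT}. We quote the following
results from \cite[Sections~1 and~2]{KPT}.

\begin{thm}[Kang--Park--Taniguchi]\label{thm:KPT}
Let $X$ be a smooth oriented $\Z/2$--homology $4$--sphere.
\begin{description}
\item[(i)] The class $\beta(X,\tilde f)$ is independent of the choice of lift of
$f$, lies in a subgroup of $\pi_1^G(S^0)$ of order two, and defines a
homomorphism $\LM:\pi_0\Diff^+(X)\to\Z/2$.
\item[(ii)] There is a diffeomorphism $f_0$ of $D^4$, equal to the identity near
the boundary and independent of $X$, whose extension by the identity from a ball
in $X$ satisfies $\LM(f_0)=1$.
\end{description}
\end{thm}

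We now describe the gluing situation. Let $X$ be as in Theorem~\ref{thm:KPT}, and
let $S\subset X$ be a union of $k\ge1$ disjoint embedded $2$--spheres. Their
normal bundles are trivial, because $b_2(X)=0$. Let $W$ be the exterior of $S$,
and $Y=\partial W$, a union of $k$ copies of $S^1\times S^2$. Then
\[X=W\cup_YC_X,\qquad C_X=\coprod_k D^2\times S^2,\]
and the result of surgery on $S$ is
\[M=W\cup_YC_M,\qquad C_M=\coprod_k S^1\times D^3.\]
By Alexander duality the circles $S^1\times\{\mathrm{pt}\}\subset Y$ form a basis
of $H_1(W;\R)=H_1(M;\R)$. Since $\chi(M)=2-2k$, it follows that $b_1(M)=k$ and
$b_2(M)=0$. Both spin structures on $S^1\times S^2$ extend over $S^1\times D^3$,
so the spin structure of $X$ determines one on $M$.

Let $\varphi$ be a diffeomorphism of $W$ which is the identity near $Y$, and let
$\varphi_X,\varphi_M$ be its extensions by the identity. A spin lift
$\tilde\varphi_X$ acts by a sign on each component of $C_X$. Using the same signs
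on $C_M$ we obtain a spin lift $\tilde\varphi_M$. The map $\varphi_M$ fixes the
core circles of $C_M$, so it acts trivially on $H^3(M;\R)\cong H_1(M;\R)$.

\begin{thm}\label{thm:gluing}
In this situation, $\beta(X,\tilde\varphi_X)=\beta(M,\tilde\varphi_M)$.
\end{thm}

\emph{Remarks.} 1. We will take $\nu_i$ to be a Thom form of the $i$'th core
circle. If $a$ is closed near that circle, then the $i$'th component of $h(a)$
is, up to sign, a logarithm of its holonomy around the circle. The equation
$h=0$ thus selects the flat connection on $Y$ which extends over $C_X$.

2. No assumption is made on the scalar curvature of $W$, or on the regularity of
any moduli space.

\medskip

The proof compares both sides with a third family, defined on $W$ with
cylindrical ends. It occupies the next three subsections.

\subsection{The ungluing map}

Give $Y$ the standard product metric. Give $C_X$ and $C_M$ metrics of positive
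scalar curvature which are cylindrical near the boundary; on $C_M$ we use the
product of $S^1$ with a metric on $D^3$. Choose a path $g_u$ of metrics on $W$,
all cylindrical near $Y$, and a path $\rho_u$ of functions supported in the
interior of $W$, whose end-points are related by $\varphi$. Let $\nu_i$ be the
pull-back to the $i$'th component of $C_M$ of a $3$--form of integral one
supported in the interior of $D^3$.

Let $Z$ be either $X$ or $M$, and write $C$ for $C_X$ or $C_M$ accordingly. For
$T\ge3$ we consider the four manifolds
\begin{align*}
Z_T&=W\cup\big([0,T]\times Y\big)\cup C, & Z_0&=\R\times Y,\\
\hat W&=W\cup\big([0,\infty)\times Y\big), &
\hat C&=\big((-\infty,T]\times Y\big)\cup C.
\end{align*}
Let $t$ be the real coordinate on the cylindrical parts. On each of these
manifolds choose a smooth function $\tau$ which equals $0$ on $W$, equals $T$ on
$C$, and equals $t$ except within distance $1$ of $W$ or $C$. We use the same
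increasing interpolation near $W$ in all cases, and translates of a single one
near $C$. For a small $\delta>0$ set
\[\|x\|_l=\|e^{\delta\tau}x\|_{L^2_l}.\]

For each of the four manifolds $N$, let $\cE_l(N)$ be the space of pairs
$(a,\Phi)$ with this norm. Let $\cF_{l-1}(N)$ be the corresponding space of
triples consisting of an imaginary function, an imaginary self-dual $2$--form and
a negative spinor. If $N$ contains $W$, we add the variable $c$ to $\cE_l(N)$.
If $N$ contains $C_M$, we add the target of $h$ to $\cF_{l-1}(N)$, with norm
$e^{\delta T}|\cdot|$.

Formula \eqref{eqn:Theta}, with the terms $c\rho$ and $h$ omitted where they do
not apply, defines
\[\Theta_T=\cD_T+\cQ_T\ \text{ on $Z_T$},\qquad
\Theta_\infty=\cD_\infty+\cQ_\infty\ \text{ on $\hat W$}.\]
On $\hat C$ and $Z_0$ we use only the linear parts, denoted $\cD_C$ and $\cD_0$.
All these maps form families over the circle. The monodromy is the spin lift of
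$\varphi$, which acts on the sections over $\hat C$ and $Z_0$ by the signs
mentioned above. Note two things:
\begin{itemize}
\item $\Theta_\infty$ is the same for $Z=X$ and $Z=M$;
\item $\cD_C$ is independent of $T$, once we translate $t$ and rescale the norms
on its source and target by the common factor $e^{-\delta T}$.
\end{itemize}

In Appendix~\ref{app:linear} we show that, for small $\delta$ and every $l\ge1$,
the operators $\cD_C$ and $\cD_0$ are invertible, and $\cD_\infty$ is Fredholm
with injective real part. For $Z=M$, it is the holonomy component that makes
$\cD_C$ invertible.

\emph{From now on, constants are independent of $T$ and $u$.}

The space $L^2_m$ is an algebra, with a multiplication constant that is uniform
over all our manifolds. Hence $\cQ_\infty$ maps bounded sets in $\cE_m(\hat W)$
to sets that are bounded in $L^2_m$ with the doubled weight $e^{2\delta\tau}$.
Such sets are precompact in $\cF_{m-1}(\hat W)$.

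Choose a smooth function $\theta:\R\to[0,\pi/2]$ which equals $0$ on
$(-\infty,1/3]$ and $\pi/2$ on $[2/3,\infty)$. Set
\[\chi_1=\cos\theta(\tau/T),\qquad\chi_2=\sin\theta(\tau/T).\]
The \emph{ungluing map} is
\begin{gather*}
U:\cE_l(Z_T)\oplus\cE_l(Z_0)\to\cE_l(\hat W)\oplus\cE_l(\hat C),\\
U(x,y)=(\chi_1x-\chi_2y,\ \chi_2x+\chi_1y).
\end{gather*}
Each product is extended by zero, and the variable $c$ is carried over to
$\hat W$. Thus the first component of $U(x,y)$ agrees with $x$ on $W$, and the
second agrees with $x$ on $C$. The same formula defines a map $U$ on the spaces
$\cF_{l-1}$, the holonomy component being carried over to $\hat C$. These maps
are $G$--equivariant and commute with the monodromy.

\begin{lemma}\label{lemma:unglue}
Fix $l\ge1$. For large $T$ the maps $U$ are isomorphisms with
$\|U^{\pm1}\|\le2$, and
\begin{description}
\item[(i)] $\|U(\cD_T\oplus\cD_0)U^{-1}-\cD_\infty\oplus\cD_C\|\le\const T^{-1}$,
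\item[(ii)] for $z\in\cE_m(\hat W)\oplus\cE_m(\hat C)$,
\[\|U(\cQ_T\oplus0)U^{-1}z-(\cQ_\infty\oplus0)z\|_{m-1}
\le\const e^{-\delta T/3}\|z\|_m^2.\]
\end{description}
\end{lemma}

\begin{proof}
Outside the band $T/3\le\tau\le2T/3$, the map $U$ identifies, up to sign, regions
of $Z_T\sqcup Z_0$ with isometric regions of $\hat W\sqcup\hat C$. The weights
and the linear operators agree on these regions. Over the band, both sides
consist of two copies of the cylinder, and $U$ rotates the two copies through the
angle $\theta(t/T)$. All derivatives of this angle are $O(T^{-1})$, which gives
the bounds on $U^{\pm1}$. Conjugation by the rotation changes the operator by a
term of order zero proportional to $T^{-1}\theta'(t/T)$. This proves (i).

For (ii), write $z=(x_1,x_2)$. The first component of $U^{-1}z$ is
$x=\chi_1x_1+\chi_2x_2$, and the expression to be estimated is
\[\big(\chi_1\cQ(x)-\cQ(x_1),\ \chi_2\cQ(x)\big).\]
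It vanishes where $\tau\le T/3$, since there $\chi_1=1$, $\chi_2=0$ and $x=x_1$.
Where $\tau\ge T/3$ we use the identity
\[e^{\delta\tau}\cQ(x)=e^{-\delta\tau}\cQ(e^{\delta\tau}x),\]
the same identity for $x_1$, and the multiplication theorem.
\end{proof}

\begin{cor}\label{cor:linear}
The real part of $\cD_\infty$ is invertible, and its quaternionic part has index
$0$. For fixed $l$ and large $T$, the real part of $\cD_T$ has an inverse whose
norm is bounded by a constant.
\end{cor}

\begin{proof}
By Lemma~\ref{lemma:unglue}\,(i) and the invertibility of $\cD_C$ and $\cD_0$,
each part of $\cD_\infty$ has the same index as the corresponding part of $\cD_T$
for large $T$. These indices vanish by Lemma~\ref{lemma:closed}. The real part of
$\cD_\infty$ is injective, hence invertible. A second application of
Lemma~\ref{lemma:unglue}\,(i) gives the last assertion.
\end{proof}

\subsection{A priori bounds}

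\begin{lemma}\label{lemma:bound}
If $\delta$ is sufficiently small, there is a constant $R>0$ such that every zero
$x$ of $\Theta_\infty$, and every zero $x$ of $\Theta_T$ for large $T$, satisfies
$\|x\|_m\le R$.
\end{lemma}

\begin{proof}
Let $x=(c,a,\Phi)$. Integration gives $c=0$, so $(a,\Phi)$ solves the
Seiberg--Witten equations in Coulomb gauge, and is smooth. On $\hat W$ it tends
to zero along the ends. Let $s$ be the scalar curvature and $\Delta=d^*d$. The
Weitzenb\"ock formula gives
\begin{equation}\label{eqn:weitz}
\Delta|\Phi|^2+\tfrac12s|\Phi|^2\le-\kappa_0|\Phi|^4
\end{equation}
for a universal $\kappa_0>0$. Evaluating at a maximum of $|\Phi|$ shows that
$|\Phi|^2\le K$ for a constant $K$.

Outside $W$, the function $s$ is bounded below by a positive constant. The first
two derivatives of $\tau$ are bounded independently of $T$ and $\delta$. For
small $\delta$ we therefore have $(\Delta+s/2)e^{-4\delta\tau}\ge0$ outside $W$.
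By \eqref{eqn:weitz}, the function
\[w=Ke^{-4\delta\tau}-|\Phi|^2\]
satisfies $(\Delta+s/2)w\ge0$ outside $W$. It is non-negative on $W$, and in the
case of $\hat W$ it tends to zero at infinity. It cannot have a negative minimum,
so
\[|\Phi|\le K^{1/2}e^{-2\delta\tau}\quad\text{everywhere.}\]
In particular $\|\Phi\|_0$ and $\|q(\Phi)\|_0$ are bounded by a constant.

The real part of the linear operator maps $(0,a)$ to $q(\Phi)$, so
Corollary~\ref{cor:linear} bounds $\|a\|_1$. Our manifolds have uniformly bounded
geometry. Bootstrapping on small balls of a fixed radius now gives uniform
pointwise bounds on $a$, $\Phi$ and any given number of their derivatives. Thus
$D\Phi+a\cdot\Phi=0$ is a linear elliptic equation with uniformly bounded
coefficients, and
\[\|\Phi\|_m\le\const\|\Phi\|_0.\]
Finally, Corollary~\ref{cor:linear} gives
$\|a\|_m\le\const\|q(\Phi)\|_{m-1}$, which is bounded.
\end{proof}

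\subsection{Completion of the proof}

Let $B$ be the bundle of balls of radius $3R$ in
$\cE_m(\hat W)\oplus\cE_m(\hat C)$, and set
\[\Psi_0=\Theta_\infty\oplus\cD_C,\qquad
\Psi_1=U(\Theta_T\oplus\cD_0)U^{-1}.\]
By Lemmas~\ref{lemma:unglue} and~\ref{lemma:bound}, and because $\cD_C$ and
$\cD_0$ are invertible, all zeros of $\Psi_0$ and $\Psi_1$ have norm at most
$2R$.

The sum of a Fredholm operator and a compact map is proper on closed bounded
sets. As the base circle is compact, there is a $\kappa>0$ such that
\[\|\Psi_0\|_{m-1}\ge\kappa\quad\text{on $\partial B$.}\]
Up to isometry $\Psi_0$ does not depend on $T$, so neither does $\kappa$. On the
other hand, Lemma~\ref{lemma:unglue} gives
\[\sup_B\|\Psi_1-\Psi_0\|_{m-1}
\le\const\big(RT^{-1}+R^2e^{-\delta T/3}\big).\]
Take $T$ so large that the right hand side is less than $\kappa$. Then
\[\Psi_r=(1-r)\Psi_0+r\Psi_1,\qquad0\le r\le1,\]
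has no zero on $\partial B$. Its quadratic part is compact and vanishes on the
real part. Its linear part is within $\const T^{-1}$ of $\cD_\infty\oplus\cD_C$.
By Corollary~\ref{cor:linear}, for large $T$ this linear part is Fredholm,
invertible on the real part, and of index $0$ on the quaternionic part.

Hence $(\Psi_r,B)$ is a homotopy of admissible pairs, and (P1)--(P3) yield
\[\beta(\Theta_T)=\beta(\Psi_1)=\beta(\Psi_0)=\beta(\Theta_\infty).\]
For fixed $T$, the weighted norms on $Z_T$ are equivalent to the usual ones, and
inserting the neck does not change the mapping torus. The left hand side is
therefore $\beta(Z,\tilde\varphi_Z)$. The right hand side is the same for $Z=X$
and $Z=M$. This proves Theorem~\ref{thm:gluing}.\qed

\section{Applications}

\subsection{Surgery diffeomorphisms}

Let $X$ be an oriented $\Z/2$--homology $4$--sphere.

\begin{defn}
A \emph{surgery diffeomorphism} of $X$ is a diffeomorphism $\varphi_X$ as in
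Theorem~\ref{thm:gluing}, for some link $S\subset X$, such that $\varphi_M$ is
smoothly isotopic to the identity of $M$.
\end{defn}

The isotopy is not required to preserve $W$. By isotopy extension, these are
exactly the diffeomorphisms obtained from loops in the space of embeddings of
$C_M$ in $M$.

\begin{thm}\label{thm:vanishing}
The homomorphism $\LM$ vanishes on every surgery diffeomorphism of $X$.
\end{thm}

\begin{proof}
Lifting the isotopy, we see that $\tilde\varphi_M$ is isotopic through spin
diffeomorphisms to one of the two lifts $\epsilon=\pm1$ of the identity of $M$.
Apply Theorem~\ref{thm:gluing} first to $\varphi$, and then to the identity of
$W$ with the lift $\epsilon$. Together with Lemma~\ref{lemma:closed} this gives
\[\beta(X,\tilde\varphi_X)=\beta(M,\tilde\varphi_M)
=\beta(M,\epsilon)=\beta(X,\epsilon).\]
By Theorem~\ref{thm:KPT}\,(i), the last class is $\LM(\mathrm{id})=0$.
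\end{proof}

\subsection{Barbells and twins}

We recall the barbell map of \cite{BG}. Let $I_1,I_2$ be two parallel properly
embedded straight arcs in $D^4$, with disjoint tubular neighbourhoods
$N_1,N_2\cong I\times D^3$. The closure $\cB$ of $D^4\setminus(N_1\cup N_2)$ is a
boundary connected sum of two copies of $S^2\times D^2$. Spinning $I_1$ once
around a meridian sphere of $I_2$ defines a loop of framed arcs in $\cB\cup N_1$.
Isotopy extension turns this loop into a diffeomorphism $b$ of $\cB$ which is the
identity near the boundary. By construction, the extension of $b$ to
$\cB\cup N_1$ is isotopic to the identity relative to the boundary.

A \emph{barbell diffeomorphism} of a $4$--manifold is obtained by embedding $\cB$
in its interior, in any way, and extending $b^{\pm1}$ by the identity.

A \emph{Montesinos twin} in an oriented $4$--manifold is a pair of embedded
$2$--spheres with trivial normal bundles which meet transversely in two points of
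opposite sign. The boundary of a regular neighbourhood $P$ of their union is a
$3$--torus. Let $\lambda$ be a loop of translations of this torus, based at the
identity. A \emph{twin twist} is a diffeomorphism given by
\[(s,y)\mapsto(s,\lambda(s)y)\]
on an outer collar $[0,1]\times\partial P$ of $P$, and by the identity elsewhere.
Here $s=1$ corresponds to $\partial P$. Every diffeomorphism of the $3$--torus is
isotopic to a linear one, so the resulting set of isotopy classes does not depend
on how $\partial P$ is identified with the standard torus. The twists of
\cite{Gay,GH} correspond to one particular choice of $\lambda$.

\begin{lemma}\label{lemma:examples}
Barbell diffeomorphisms and twin twists of $X$ are isotopic to surgery
diffeomorphisms.
\end{lemma}

\begin{proof}
Let $\cB\subset X$. The boundary of $\cB$ contains $\cB\cap N_1=I\times S^2$.
After rounding corners, an outer collar of this piece is a tubular neighbourhood
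$D^2\times S^2$ of a sphere $S$. It meets $\cB$ precisely in $I\times S^2$, where
$I$ is now an arc in $\partial D^2$. Surgery on $S$ replaces this neighbourhood
by $S^1\times D^3$, which contains $I\times D^3$. Hence the embedding of $\cB$ in
$W$ extends to an embedding of $\cB\cup N_1$ in $M$. The extension of $b$ to $M$
is therefore isotopic to the identity.

Now consider a twin, and let $S$ be its first sphere. Then $P$ is the union of
$D^2\times S$ and a disc bundle over an annulus $A$, namely the second sphere
with two discs removed. Surgery on $S$ replaces $D^2\times S$ by $S^1\times D^3$.
The disc bundle is attached along the product of $S^1$ with two disjoint discs in
$\partial D^3$. Join the centres of these discs by an unknotted arc
$\alpha\subset D^3$. We see that the surgery turns $P$ into a disc bundle over the
closed surface $A\cup(S^1\times\alpha)$. This surface is a torus, because the
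intersection points have opposite signs, and its Euler number is zero, because
$b_2(M)=0$. Thus $P$ becomes $T^2\times D^2$.

The translations of the boundary extend to an action of $T^3$ on $T^2\times D^2$.
For $0\le r\le1$, define a diffeomorphism of $M$ to be $\lambda(r)$ on
$T^2\times D^2$, to be $(s,y)\mapsto(s,\lambda(rs)y)$ on the collar, and to be
the identity elsewhere. After smoothing at the ends of the collar, this is an
isotopy from the identity to the twist.
\end{proof}

\begin{thm}\label{thm:generation}
Let $X$ be a smooth oriented $\Z/2$--homology $4$--sphere, for instance $S^4$.
\begin{description}
\item[(i)] The surgery diffeomorphisms generate a proper subgroup of
$\pi_0\Diff^+(X)$. In particular, $\pi_0\Diff^+(X)$ is not generated by barbell
diffeomorphisms and twin twists.
\item[(ii)] If $V\subset X$ is a non-empty compact codimension~$0$ submanifold,
then the mapping class group of $V$ relative to its boundary is not generated by
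barbell diffeomorphisms and twin twists. This applies to $D^4$, $S^1\times D^3$
and $S^2\times D^2$.
\end{description}
\end{thm}

\begin{proof}
By Theorem~\ref{thm:vanishing} and Lemma~\ref{lemma:examples}, all the
diffeomorphisms listed in (i) lie in the kernel of the homomorphism $\LM$. By
Theorem~\ref{thm:KPT}\,(ii), $f_0$ does not. For (ii), place $f_0$ in a ball in
$V$, extend all diffeomorphisms of $V$ to $X$ by the identity, and apply the same
argument.
\end{proof}

\subsection{Manifolds with positive first Betti number}

Read in the opposite direction, the gluing theorem carries information from $X$
to $M$. The next result was proved in \cite{KPT} for $b_1=0$, without the
assertion about barbells and twins. It covers, for example, the product of $S^1$
with any $\Z/2$--homology $3$--sphere, and all connected sums of such products.

\begin{thm}\label{thm:b1}
Let $M$ be a closed, connected, oriented smooth $4$--manifold with
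$H_2(M;\Z/2)=0$. Let $f$ be the extension of $f_0$ by the identity from a ball in
$M$.
\begin{description}
\item[(i)] The map $f$ is topologically isotopic to the identity. It is not
smoothly isotopic to the identity, nor to any product of barbell diffeomorphisms
and twin twists.
\item[(ii)] The space of metrics of positive scalar curvature on $M$ is empty or
disconnected.
\end{description}
\end{thm}

\begin{proof}
Choose a framed link $\gamma\subset M$, disjoint from the ball, whose components
form a basis of $H_1(M;\Z/2)$. Let $W$ be its exterior, and let $X$ be the result
of surgery on $\gamma$. Then $H_1(X;\Z/2)=0$ and $\chi(X)=2$, so $X$ is a
$\Z/2$--homology sphere. If $\gamma$ is non-empty, $M$ is recovered from $X$ by
surgery on the belt spheres, as in Theorem~\ref{thm:gluing}. If $\gamma$ is
empty, then $M=X$ and the argument below needs no gluing.

(i) The topological isotopy is given by the Alexander trick. Suppose $f$ is
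smoothly isotopic to a product $p$, possibly empty, of barbell diffeomorphisms
and twin twists. Each factor is supported in a regular neighbourhood of a
$2$--complex. By general position we may move each of these neighbourhoods into
the interior of $W$, without changing the isotopy class of the factor. Then
$\varphi=fp^{-1}$ is supported in the interior of $W$, and $\varphi_M$ is
isotopic to the identity. Theorem~\ref{thm:vanishing} gives
$\LM(\varphi_X)=0$.

The factors of $p_X$ are barbell diffeomorphisms and twin twists of $X$, so
$\LM(p_X)=0$ as well. Hence $\LM(f_X)=0$, which contradicts
Theorem~\ref{thm:KPT}\,(ii).

(ii) Theorems~\ref{thm:KPT} and~\ref{thm:gluing} give $\beta(M,\tilde f)\ne0$.
Suppose a metric $g$ of positive scalar curvature can be joined to $f_*g$ through
such metrics, and use this path to define $\Theta=\cD+\cQ$. For $0\le r\le1$, the
Weitzenb\"ock formula shows that every zero of $\cD+r\cQ$ has $\Phi=0$. Since the
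real part of $\cD$ is invertible, the only zero is the origin. In particular the
index~$0$ operator $\cD$ is invertible. Now (P1) and (P3) give
$\beta(M,\tilde f)=\beta(\cD)=0$, a contradiction.
\end{proof}

\appendix

\section{The linear operators on the pieces}
\label{app:linear}

Over a cylinder, our linear operator is a bundle isomorphism composed with
$\partial_t+A$, where $A$ is a self-adjoint elliptic operator on $Y$. The spinor
part of $A$ is invertible, since $Y$ has positive scalar curvature. The kernel of
the real part is given by the harmonic functions and $1$--forms on $Y$. On each
component it is spanned by the forms $i\,dt$ and $i\,d\vartheta$, where
$\vartheta$ is the angle on $S^1$.

Take $\delta>0$ smaller than the absolute value of every non-zero eigenvalue of
$A$. We use the following standard facts \cite{LMc}, \cite[Chapter~3]{Don}.
\begin{itemize}
\item With our weights, the operator is invertible on $\R\times Y$, and is
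Fredholm on $\hat W$ and $\hat C$.
\item Elements of the kernel on $\hat W$, and of the kernel of the adjoint on
$\hat C$, decay exponentially together with their derivatives.
\item On $\hat C$, where the weight allows slow growth, an element of the kernel
is the sum of an element of $\ker A$ and an exponentially decaying term.
\end{itemize}

\begin{prop}
For every $l\ge1$, the operator $\cD_C:\cE_l(\hat C)\to\cF_{l-1}(\hat C)$ is
invertible, and the real part of $\cD_\infty$ is injective.
\end{prop}

\begin{proof}
We begin with $\hat W$. Suppose $d^*a+c\rho=0$ and $d^+a=0$. Since $a$ decays,
integration gives $c=0$, and Stokes' theorem gives
\begin{equation}\label{eqn:closed}
\int|da|^2=\Big|\int da\wedge da\Big|=0.
\end{equation}
The periods of $a$ around the circles $S^1\times\{\mathrm{pt}\}$ in the ends
vanish, again by decay. These circles span $H_1(W;\R)$, so $a=d\xi$ for a bounded
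harmonic function $\xi$. Integration by parts gives $a=0$.

For $\hat C$ we may treat each component separately. A spinor in the kernel of
the Dirac operator or its adjoint decays exponentially, and so vanishes by the
Lichnerowicz formula.

Next we show that $d^*+d^+$ is surjective on $\hat C$. An element of the kernel
of its adjoint is a decaying pair $(\xi,\omega)$, consisting of a function and a
self-dual form, with $d\xi+d^*\omega=0$. The two terms are $L^2$--orthogonal, so
both vanish. Hence $\xi=0$ and $\omega$ is closed. Up to sign,
$\|\omega\|_{L^2}^2$ is then the square of a class in $H^2(C,\partial C)$. The
intersection forms of $D^2\times S^2$ and $S^1\times D^3$ are zero, so
$\omega=0$.

Finally, let $a$ be in the kernel of $d^*+d^+$ on $\hat C$. Along the end,
\[a=c_1\,dt+c_2\,d\vartheta+(\text{exponentially decaying term}).\]
Thus $a$ is bounded and $da$ decays, so \eqref{eqn:closed} again shows that $a$
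is closed. Integrating $d^*a=0$ gives $c_1=0$. If $c_2=0$ as well, then $a$ is
exact and decays, and as before $a=0$.

On $D^2\times S^2$ the circle $S^1\times\{\mathrm{pt}\}$ bounds a disc, so
$c_2=0$ and the kernel is trivial. On $S^1\times D^3$ the form $d\vartheta$ is
parallel, so the kernel is spanned by $i\,d\vartheta$. The holonomy component $h$
maps this line isomorphically onto $i\R$. In both cases $\cD_C$ is invertible.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bauer}
S.~Bauer.
\newblock A stable cohomotopy refinement of Seiberg--Witten invariants: II.
\newblock \emph{Invent. Math.}, 155:21--40, 2004.

\bibitem{BF}
S.~Bauer and M.~Furuta.
\newblock A stable cohomotopy refinement of Seiberg--Witten invariants: I.
\newblock \emph{Invent. Math.}, 155:1--19, 2004.

\bibitem{BG}
R.~Budney and D.~Gabai.
\newblock Knotted $3$--balls in $S^4$.
\newblock arXiv:1912.09029.

\bibitem{Don}
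S.~K. Donaldson.
\newblock \emph{Floer Homology Groups in Yang--Mills Theory}.
\newblock Cambridge University Press, 2002.

\bibitem{Fr}
K.~A. Fr{\o}yshov.
\newblock Monopoles over $4$--manifolds containing long necks, II.
\newblock Preprint, 2005.

\bibitem{GGH}
D.~Gabai, D.~T. Gay, and D.~Hartman.
\newblock Pseudo-isotopy and diffeomorphisms of the $4$--sphere I: loops of
spheres.
\newblock Preprint, 2025.

\bibitem{Gay}
D.~T. Gay.
\newblock Diffeomorphisms of the $4$--sphere, Cerf theory and Montesinos twins.
\newblock \emph{Algebr. Geom. Topol.}, 25, 2025.

\bibitem{GH}
D.~T. Gay and D.~Hartman.
\newblock Relations amongst twists along Montesinos twins in the $4$--sphere.
\newblock \emph{Algebr. Geom. Topol.}, 25, 2025.

\bibitem{HWZ}
H.~Hofer, K.~Wysocki, and E.~Zehnder.
\newblock Sc-smoothness, retractions and new models for smooth spaces.
\newblock \emph{Discrete Contin. Dyn. Syst.}, 28:665--788, 2010.

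\bibitem{KPT}
S.~Kang, J.~Park, and M.~Taniguchi.
\newblock Exotic diffeomorphisms and psc metrics on the $4$--sphere.
\newblock arXiv:2611.37808.

\bibitem{KLS}
T.~Khandhawit, J.~Lin, and H.~Sasahira.
\newblock Unfolded Seiberg--Witten Floer spectra, II: relative invariants and the
gluing theorem.
\newblock \emph{J. Differential Geom.}, 124, 2023.

\bibitem{Kos}
D.~Kosanovi\'c.
\newblock Diffeomorphisms of $4$--manifolds from graspers.
\newblock Preprint, 2024.

\bibitem{LinMuk}
J.~Lin and A.~Mukherjee.
\newblock Family Bauer--Furuta invariant, exotic surfaces, and Smale conjecture.
\newblock \emph{J. Assoc. Math. Res.}, 3, 2025.

\bibitem{LMc}
R.~B. Lockhart and R.~C. McOwen.
\newblock Elliptic differential operators on noncompact manifolds.
\newblock \emph{Ann. Scuola Norm. Sup. Pisa Cl. Sci.}, 12:409--447, 1985.

\bibitem{MPT}
J.~Miyazawa, J.~Park, and M.~Taniguchi.
\newblock A satellite formula for real Seiberg--Witten Floer homotopy types.
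\newblock Preprint, 2025.

\bibitem{Qiu}
H.~Qiu.
\newblock Surgery formulas for Seiberg--Witten invariants and family
Seiberg--Witten invariants.
\newblock arXiv:2411.10392.

\bibitem{Szymik}
M.~Szymik.
\newblock Characteristic cohomotopy classes for families of $4$--manifolds.
\newblock \emph{Forum Math.}, 22:509--523, 2010.

\bibitem{Wat}
T.~Watanabe.
\newblock Some exotic nontrivial elements of the rational homotopy groups of
$\Diff(S^4)$.
\newblock arXiv:1812.02448.

\end{thebibliography}

\end{document}
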